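\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{example}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\V}{\mathcal V}
\newcommand{\Q}{\mathcal Q}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\e}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\g}{\gamma}
\newcommand{\p}{\partial}
\newcommand{\les}{\lesssim}
\newcommand{\osc}{\operatorname{osc}}
\numberwithin{equation}{section}

\begin{document}
\title{Carleson--Radon transforms with arbitrary real exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide when the Hilbert transform along $([t]^{\alpha_1},[t]^{\alpha_2})$, maximally modulated by all phases $\sum_ja_j[t]^{\beta_j}$, is bounded on $L^p(\R^2)$. The exponents are arbitrary positive reals, and each power may be even or odd. For $\alpha_1\ne\alpha_2$, the operator is bounded for all $1<p<\infty$ if the two branches of the curve have the same resonances, and for no $p$ otherwise. This settles the most general planar problem on a list of Hsu and Lie. The main step is a single-scale inverse theorem with polynomial bounds, valid for transcendental curves.
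\end{abstract}
\maketitle

\section{Introduction}
\subsection{Motivation and main results}
Let $[t]^\beta$ stand for $|t|^\beta$ or $\operatorname{sgn}(t)|t|^\beta$. Fix positive numbers $\alpha_1\ne\alpha_2$, distinct positive numbers $\beta_1,\dots,\beta_d$, and a parity for each of these $d+2$ powers. Put
$$\g(t)=([t]^{\alpha_1},[t]^{\alpha_2}),\qquad \V=\operatorname{span}_\R\{[t]^{\beta_1},\dots,[t]^{\beta_d}\}.$$
We study the Carleson--Radon transform
$$\mathcal Cf(x)=\sup_{P\in\V}\ \sup_{0<r<R}\Big|\int_{r<|t|<R}f(x-\g(t))e^{iP(t)}\frac{dt}t\Big|,\qquad x\in\R^2.$$

For Calder\'on--Zygmund kernels, maximal modulations were studied by Carleson \cite{Ca} and Fefferman \cite{Fe} for linear phases. Polynomial phases were treated by Stein and Wainger \cite{SW}, Lie \cite{Li} and Zorin-Kranich \cite{ZK}. One-parameter families of non-polynomial phases appear in Guo \cite{Gu}, Guo, Roos and Yung \cite{GRY}, and Wan \cite{Wa}.

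Pierce and Yung \cite{PY} introduced the Radon version on the paraboloid. Further results there are due to Anderson, Maldague, Pierce and Yung \cite{AMPY}, Becker \cite{Be}, Zhang \cite{Zh} and Zhu \cite{Zhu}. In the plane, partial suprema were bounded in \cite{GPRY}. Beltran, Guo and Hickman \cite{BGH} treated the parabola with the phases $at^3$. Hsu and Lie \cite{HL1} treated $d=1$ with any three distinct real exponents, and later \cite{HL2} the degree one resonant case in all dimensions. The hierarchy of open problems in \cite[Section 1.2]{HL1} contains the following two, of which the second is the last on the list.
\begin{itemize}
\item {\bf Question} 1: Is $\mathcal C$ bounded for $d\ge2$ when all the exponents are distinct?
\item {\bf Question} 2: What happens without restrictions on the exponents, so that resonances of any order may occur?
\end{itemize}

To state the answer, associate with a real polynomial $Q$ on $\R^2$ the functions
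$$Q^x(t)=Q(x-\g(t))-Q(x).$$
Let $\Q$ be the space of those $Q$ for which $Q^x\in\V$ for all $x$. Then $\mathcal C(e^{iQ}f)=\mathcal Cf$ for $Q\in\Q$. Let $\Q_\pm\supset\Q$ be the space of those $Q$ for which every $Q^x$ agrees with an element of $\V$ on the half-line $\pm t>0$.

\begin{thm}\label{main}
If
\begin{equation}\label{res}
\Q_+=\Q_-=\Q,
\end{equation}
then
\begin{equation}\label{bound}
\|\mathcal Cf\|_p\les\|f\|_p,\qquad 1<p<\infty.
\end{equation}
If \eqref{res} fails, then \eqref{bound} fails for every $p$, even with the principal value in place of the maximal truncation.
\end{thm}

We add some comments.
\begin{itemize}
\item The spaces $\Q_\pm$ are closed under differentiation. If one of them contains a nonconstant polynomial, it contains a nonconstant affine one, and then some $\alpha_i$ equals some $\beta_j$. So the answer to Question 1 is yes.
\item Integer powers, in particular the parabola with all polynomial phases, are included. The point of the theorem, however, is that neither the curve nor the phases need be algebraic.
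\item The same criterion, with $Q$ of one variable, decides the boundedness of $\sup_{P\in\V}|\int f(x-[t]^{\alpha_1})e^{iP(t)}dt/t|$ on $L^p(\R)$. For sufficiency, take $\alpha_2$ outside the rational span of the other exponents, so that the elements of $\Q_\pm$ do not depend on $x_2$. Then test \eqref{bound} on $f(x_1)\chi(x_2/R)$ and let $R\to\infty$. Necessity is proved as in Section \ref{sharp}.
\item This also covers $\alpha_1=\alpha_2$ with equal parities. With opposite parities, the multiplier for $P=0$ is already logarithmically unbounded.
\end{itemize}

\begin{example}
Suppose that among the functions $\g_1^k\g_2^l$ and $[t]^{\beta_j}$, any two with the same exponent have the same parity. Then \eqref{res} holds, since their linear combinations are determined by either half-line. This applies to $\g=(t,|t|^\alpha)$, with $\alpha$ irrational, and the phases $\sum_{k+l\le n}a_{kl}t^k|t|^{l\alpha}$. Here every polynomial of degree at most $n$ is a modulation symmetry.

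In contrast, \eqref{res} fails for $\g=(t,t|t|)$ with the phases $at$, because $x_1^2+x_2\in\Q_+\setminus\Q$. This polynomial is the symmetry of the parabola noted in \cite{Be,HL1}. A simpler parity obstruction, the phase $a|t|$ on the line, appears in \cite{Gu}.
\end{example}

\subsection{Strategies and novelties}
Our argument resembles the following scheme of \cite{Wa}, which builds on \cite{SW,GRY,Se}. Each phase has a threshold scale. Below it the phase is dropped, and a truncated singular integral remains. Above it one proves a single-scale estimate with a power gain, and sums over the scales with a logarithmic loss. Modulation symmetries defeat this scheme if the threshold depends only on $P$. We measure it relative to phases $Q\in\Q$ extracted from $f$.
\begin{itemize}
\item The phases are selected greedily and exceptional sets are removed, in the spirit of \cite{Ca}. Seeger's summation argument is replaced by the familiar small-to-large count of merging clusters.
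\item The single-scale estimate says that the maximal operator is small unless $f$ correlates with some $e^{iQ}$. Repeated differencing never terminates for irrational exponents. We therefore localize, as in \cite{CDR}, and pass through a sequence of scales at each of which the curves can be replaced by lines.
\item For lines we prove a real analogue of the low-degree test of \cite{AS}. It uses the dual--difference interchange \cite{PP}, the symmetry argument of \cite{GT}, and a ring argument modelled on \cite{KT,GKZ}. The last is carried out in the dual numbers, and excludes approximate derivations of $\R$.
\end{itemize}

\subsection{Organization of the paper}
Section \ref{pre} collects standard facts. Section \ref{red} reduces \eqref{bound} to Propositions \ref{long} and \ref{struct}. The first is proved in Section \ref{slong}. The second is reduced in Section \ref{sstruct} to a single-scale estimate, which occupies Sections \ref{ssingle} and \ref{slines}. Section \ref{sharp} shows that \eqref{res} is necessary.

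\subsection{Notation}
The constants $c,C>0$ may change from line to line. They may depend on $\g$, $\V$, and any exponents and degree bounds that have been fixed. We write $\osc_Jw=\sup_Jw-\inf_Jw$. After a power substitution in $t$ and an exchange of coordinates, we may assume $\alpha_1=1<\alpha_2=\alpha$. We assume \eqref{res} until Section \ref{sharp}.

\section{Preliminaries}\label{pre}
\subsection{Useful estimates on the phases}
Let $W$ be a fixed finite-dimensional space of real functions $\sum_\mu t^\mu q_\mu(y)$, with polynomials $q_\mu$, on the product of $[1/4,4]$ and a box. We use the sublevel and van der Corput estimates (cf.\ \cite{SW})
\begin{align}
|\{|w|\le\e\|w\|\}|&\les\e^c\qquad(w\ne0),\label{sub}\\
\Big|\int_Je^{iw}\phi\Big|&\les(1+\osc w)^{-c}\|\phi\|_{C^1}.\label{vdc}
\end{align}
In \eqref{vdc}, $w$ depends on $t$ alone or on $y$ alone, $J$ is any sub-box, and the oscillation is taken over the whole domain.

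Suppose that $W$ is spanned by $N$ distinct powers of $t$, including $1$. Their Wronskian does not vanish, so Taylor's formula gives
\begin{equation}\label{jet}
\osc_Jw\sim\sum_{1\le j<N}|J|^j|w^{(j)}(t_0)|,\qquad t_0\in J.
\end{equation}
Hence $|w^{(j)}|\les|J|^{-j}\osc_Jw$ on $J$ for all $j\ge1$. Also, $w$ is within $O(|J|\osc_Jw)$ of a polynomial of degree less than $N$ on $J$.

\begin{lemma}\label{null}
Let $\mathcal L=t\p_t\prod_j(t\p_t-\beta_j)$. There are finitely many constant coefficient operators $D_\mu$ with
$$\mathcal L[Q(x-\g(t))]=\s\sum_\mu t^\mu(D_\mu Q)(x-\g(t)),\qquad t>0.$$
For some $m_0$, the ideal they generate contains every $\p^\nu$ with $|\nu|=m_0$. In particular, $\Q_+=\bigcap_\mu\ker D_\mu$ consists of polynomials of degree less than $m_0$.
\end{lemma}
\begin{proof}
The identity is the chain rule. The symbol $\sum t^\mu D_\mu(\zeta)$ is a polynomial in $\zeta_1t$ and $\zeta_2t^\alpha$ with top part $(-\zeta_1t-\alpha\zeta_2t^\alpha)^{d+1}$. It is unbounded as $t\to\infty$ for every $\zeta\in\mathbb C^2\setminus\{0\}$. So the $D_\mu$ have no common zero other than $0$, and the Nullstellensatz applies.
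\end{proof}

\subsection{An elementary decomposition}
For $s\in\mathbb Z$ and $P=\sum a_j[t]^{\beta_j}$, put $\|P\|_s=\sum|a_j|2^{s\beta_j}$ and
$$T_s^\pm(f,P)(x)=\int_{2^s}^{2^{s+1}}f(x-\g(\pm t))e^{iP(\pm t)}\frac{dt}t,\qquad H_sf=T_s^+(f,0)-T_s^-(f,0).$$
For $Q\in\Q$ we have
\begin{equation}\label{conj}
T_s^\pm(f,P)(x)=e^{iQ(x)}T_s^\pm(e^{-iQ}f,P+Q^x)(x).
\end{equation}

Let $\D_s$ be the grid of dyadic rectangles with sides $\ell_1=2^s$ and $\ell_2=2^{\lfloor\alpha s\rfloor}$, and write $s(I)=s$ for $I\in\D_s$. Let $I^*$ be the dilate of $I$ by a fixed odd factor, so large that $I\pm\g(t)\subset I^*$ for $|t|\le2^{s+1}$.

A \emph{bump} on $I$ is a function $\phi\in C^1(I)$, extended by zero, with $\|\phi\|_\infty+\sum\ell_i\|\p_i\phi\|_\infty\le1$. An \emph{atom} on $I$ is a product $\phi e^{iQ}$ with $Q\in\Q$. Atoms restrict to atoms on dyadic subrectangles.

Write $\|Q\|_I=\osc_IQ$. The space $\Q$ is finite-dimensional and invariant under translations and under the dilations that preserve $\g$. Moreover, $Q^x=0$ for all $x$ only if $Q$ is constant. Equivalence of norms gives
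\begin{equation}\label{norms}
\sup_{x\in I^*}\|Q^x\|_{s(I)}\sim\|Q\|_I,\qquad \|Q\|_{J}\les2^{s(J)-s(I)}\|Q\|_I\quad(J\subset I).
\end{equation}

\subsection{Unmodulated operators}
Let $\M$ be the maximal operator over the rectangles $I^*$, and let $\M_\g$ be the maximal operator along $\g$. These operators and $H_*h=\sup_{a<b}|\sum_{a<s\le b}H_sh|$ are bounded on $L^p$ for $1<p<\infty$; see \cite{DR}. The averages $T_0^\pm(\cdot,0)$ map $L^{3/2}$ to $L^3$ \cite{Lit}, hence $L^2$ to $L^4$.

Let $\E_s$ be the conditional expectation for $\D_s$, and let $\Delta_s=\E_{s-1}-\E_s$. Then $\|H_s\Delta_{s+k}\|_{2\to2}\les2^{-c|k|}$. For $k\ge0$ this holds because $H_s$ annihilates constants. For $k<0$ it follows from the Fourier decay $|\xi|^{-1/2}$ of a curved arc and Poincar\'e's inequality. The same bound holds for the adjoint of $H_s$. Doob's inequality therefore gives
\begin{equation}\label{doob}
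\Big\|\sup_{a<b}\Big|\sum_{a<s\le b}\Delta_{s+k'}H_s\Delta_{s+k}h\Big|\Big\|_2\les2^{-c(|k|+|k'|)}\|h\|_2.
\end{equation}

\section{Reduction of the maximal inequality \eqref{bound}}\label{red}
Call a scale $s$ \emph{$\de$-quiet} for $h$ at $x$ if $|H_sh(x)|\le\de$ and
\begin{equation}\label{quiet}
|\langle h,\phi\rangle|\le\de|I|\quad\text{for every bump $\phi$ on every $I\in\D_s$ with $x\in I^*$.}
\end{equation}

\begin{prop}\label{long}
Let $|h|\le1$, let $I_0$ be a dyadic rectangle, let $0<\e\le\de\le1/2$, and put $L=\log(1/\e)$. For all $x\in I_0^*$ outside a set of measure $O(\e|I_0|)$,
$$\Big|\sum_{a<s\le b}H_sh(x)\Big|\les L^2\de^c$$
whenever $b\le s(I_0)$ and all $s\in(a,b]$ are $\de$-quiet at $x$. For fixed $p>1$, the same holds with $\de^{1/p}$ in place of $\de^c$ at the points where $\M h(x)\le\de$.
\end{prop}

Fix a bounded function $f$ of bounded support, and a finite range of scales $|s|\le s_0$. No constant will depend on $s_0$. Let $\mathfrak a_s(x,P)$ be the supremum of $|T_s^\pm(f,P)(x)|$ and of the numbers
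$$|I|^{-1}|\langle f,\phi e^{iQ}\rangle|,$$
where $I\in\D_s$, $x\in I^*$, and $\phi e^{iQ}$ is an atom on $I$ with $\|P+Q^x\|_s\le1$.

\begin{prop}\label{struct}
For $0<\e\le1/2$ there is a finite list of pairs $(I_i,Q_i)$, with $Q_i\in\Q$ and $\sum|I_i|\le\e^{-C}\|f\|_2^2$, such that the following holds for all $x$ outside a set of measure $\e\|f\|_2^2$. If $\mathfrak a_s(x,P)>\e$, then for some $i$,
$$x\in I_i^*,\qquad s\le s(I_i),\qquad\|P+Q_i^x\|_s\le\e^{-C}.$$
\end{prop}

\begin{proof}[Proof of \eqref{bound}]
Up to $O(\M_\g f)$, it suffices to bound
$$\mathcal C'f=\sup_{P}\sup_{a<b}\Big|\sum_{a<s\le b,\ |s|\le s_0}(T_s^+-T_s^-)(f,P)\Big|.$$
By restricted weak type interpolation, it is enough to show that
\begin{equation}\label{rwt}
|\{\mathcal C'f>C_p\la\}|\les_p\la^{-p}|F|\quad\text{for }|f|\le1_F,\ 1<p<\infty.
\end{equation}
We may assume $\la\le1/2$ or $\la\ge2$. Put $\de_m=2^{-m}\min(\la,1/\la)^A$, with $A\ge p$ large. Apply Proposition \ref{struct} with $\e=\de_m$ for each $m\ge0$. The exceptional sets have total measure $O(\de_0|F|)$, and we discard them.

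Given $x$ and $P$, let $\sigma_m$ be the largest $s$ with $\mathfrak a_s(x,P)>\de_m$, or $-s_0-1$ if there is none. The sequence $\sigma_m$ is nondecreasing, and scales above all the $\sigma_m$ contribute zero. If $\sigma_m\ge-s_0$, the $m$th list contains a pair $(I,Q)$ with $x\in I^*$, $\sigma_m\le s(I)$ and $\|P+Q^x\|_{\sigma_m}\le\de_m^{-C}$. For a suitable integer $L_m\sim\log(1/\de_m)$, it follows that
$$\sum_{s\le\sigma_m-L_m}\|P+Q^x\|_s\le\de_m.$$
Put $h=e^{-iQ}f$. By \eqref{conj}, the summands with $s\le\sigma_m-L_m$ equal $e^{iQ(x)}H_sh(x)$, up to errors of total size $O(\de_m)$.

Let $m\ge1$. The scales in $(\sigma_{m-1},\sigma_m-L_m]$ are $C\de_m$-quiet for $h$ at $x$. Apply Proposition \ref{long} to every pair of the list, with $\e$ a large power of $\de_m$. This removes a set of measure $O(\de_m|F|)$, which does not depend on $P$. Each of the remaining scales in $(\sigma_{m-1},\sigma_m]$ contributes $O(\de_m)$, and there are at most $L_m$ of them. So all the scales above $\sigma_0$ contribute
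$$\les\sum_mL_m^2\de_m^c\les\de_0^{c/2}\les\la,$$
provided $A$ is large.

It remains to treat $s\le\sigma_0$. If $\la\ge2$, the top $L_0$ scales contribute $O(L_0)=O(\la)$. The others contribute at most $H_*(h1_{I^{**}})(x)+O(1)$. For every finite $q$, this maximal function exceeds $\la$ on a set of measure $O_q(\la^{-q}|I|)$. Sum over the list and take $q$ large.

If $\la\le1/2$, choose $1<p_2<p_1<p$ and put $\de=\la^{p_1}$. Discard the set $\{\M1_F+\M_\g1_F>c\de\}$, whose measure is $O(\de^{-p/p_1}|F|)$. At the remaining points every scale is $\de$-quiet for $h$, and $\M h\le\de$. Apply the second part of Proposition \ref{long} with $\e$ a large power of $\de_0$. The scales $s\le\sigma_0$ contribute $O(L_0\de+L_0^2\de^{1/p_2})=O(\la)$. This proves \eqref{rwt}.
\end{proof}

\section{The non-oscillatory estimate: proof of Proposition \ref{long}}\label{slong}
\subsection{A local estimate}
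We claim that there is $\theta\les\de^c$ with the following property. For every dyadic $J$, and all $x\in J$ outside a set of measure $|J|/4$,
\begin{equation}\label{loc}
\Big|\sum_{a<s\le b}H_sh(x)\Big|\le\theta\quad\text{if $b\le s(J)$ and all $s\in(a,b]$ are $3\de$-quiet at $x$.}
\end{equation}

We may replace $h$ by $h1_{J^*}$. Put $\kappa=C\de^{1/4}$ and $\ell=\lfloor c\log(1/\de)\rfloor$, with $c$ small. Let $\chi_j$ be the indicator of the union of those rectangles in $\D_j$ on which $|\E_{j-1}h|\le\kappa$. Set $h_1=\sum_j\chi_j\Delta_jh$. The convex function $\psi(z)=(\kappa^2+|z|^2)^{1/2}-\kappa$ has Hessian $\gtrsim1/\kappa$ on $|z|\le\kappa$. Hence
$$\|h_1\|_2^2\les\kappa\sum_j\int\big(\psi(\E_{j-1}h)-\psi(\E_jh)\big)\le\kappa\|h\|_1\les\kappa|J|.$$

Let $a<s\le b-\ell$, and let $R\in\D_{s+\ell}$ contain $x$. Apply \eqref{quiet} at scale $s+\ell$ to smooth approximations of the indicators of subrectangles. This gives $|\E_{s-\ell-1}h|\les2^{C\ell}\de^{1/2}$ on $R^*$, and this bound is at most $\kappa$. Thus $H_s\Delta_{s+k}(h-h_1)(x)=0$ for $|k|\le\ell$. The sum in \eqref{loc} is therefore bounded by
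$$3\ell\de+H_*h_1+\sup_{a<b}\Big|\sum_{a<s\le b}\sum_{|k|>\ell}H_s\Delta_{s+k}(h-h_1)\Big|.$$
By \eqref{doob}, this has $L^2(J)$ norm $O(\de^c|J|^{1/2})$, which proves the claim.

If $J$ meets $\{\M h\le\de\}$, then $\|H_*(h1_{J^*})\|_p^p\les\de|J|$. In that case \eqref{loc} holds with $\theta=C_p\de^{1/p}$.

\subsection{Iteration}
Put $\tilde H_s=\E_{s-n}H_s$, where $n=\lceil CL\rceil$. By \eqref{doob}, on each dyadic $J$ we have
\begin{equation}\label{err}
\sup_{a<b\le s(J)}\Big|\sum_{a<s\le b}(H_s-\tilde H_s)h\Big|\le\e
\end{equation}
outside a set of measure $\e|J|/2$.

Call $(a,b]$ an \emph{excursion} at $x$ if every $s\in(a,b]$ satisfies \eqref{quiet} and $|\tilde H_sh(x)|\le2\de$, while $|\sum_{a<s\le b}\tilde H_sh(x)|>\theta+\de$. For the second assertion of the proposition, require also that the rectangle of $\D_b$ containing $x$ meets $\{\M h\le\de\}$.

By \eqref{loc} and \eqref{err}, at most half of any $J$ has an excursion with $b\le s(J)$. Whether $(a,b]$ is an excursion depends only on the rectangle of $\D_{a-n}$ containing $x$. Stop when the first excursion ends, and start again $n$ scales lower. It follows that the points having $n$ excursions below $s(I_0)$, separated by gaps of $n$ scales, occupy a proportion at most $2^{-n}\le\e$ of $I_0^*$.

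Take any other point at which \eqref{err} holds up to scale $s(I_0)$, and descend through a quiet range. Each time the partial sum exceeds $\theta+\de$, skip $n$ scales and begin a new sum. This happens fewer than $n$ times, so the total is $O(n\theta+n^2\de)$.\qed

\section{A reduction of Proposition \ref{struct}}\label{sstruct}
For a dyadic rectangle $I$, define
$$A_Iw=\sup_{P,\pm}|T^\pm_{s(I)}(w1_I,P)|,\qquad\|w\|_{u,I}=\sup_{\varphi\text{ atom on }I}|I|^{-1}|\langle w,\varphi\rangle|.$$
The function $A_Iw$ is supported in $I^*$. The following lemma is proved in the next two sections.

\begin{lemma}\label{single}
There is $q>2$ such that $\|A_Iw\|_q^q\les\|w\|_{u,I}^{q-2}\|w1_I\|_2^2$.
\end{lemma}

\subsection{Selection of the phases}
Fix a small $\de>0$. Start with the remainder $r=f$, and go through the rectangles in order of decreasing scale. As long as $\|r\|_{u,I}>\de$, choose an atom $\varphi$ on $I$ with $\operatorname{Re}\langle r,\varphi\rangle>\de|I|$, and replace $r$ by $r-\de\varphi$. Each step lowers $\|r\|_2^2$ by at least $\de^2|I|$. We obtain finitely many atoms $\varphi_i=\phi_ie^{iQ_i}$ on rectangles $I_i$. With $f_I^\de=\de\sum_{I_i\supset I}\varphi_i$, they satisfy
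\begin{equation}\label{greedy}
\sum|I_i|\le\de^{-2}\|f\|_2^2,\qquad\|f-f_I^\de\|_{u,I}\le\de,\qquad\|(f-f_I^\de)1_I\|_2\le\|f\|_2.
\end{equation}

\begin{lemma}\label{cluster}
Outside a set of measure $O(\de^c\|f\|_2^2)$, we have $\sup_IA_I(f_I^{\de/2}-f_I^\de)\les\de^c$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{struct}]
Let $\de$ be a large power of $\e$. By Lemma \ref{single} and \eqref{greedy}, $A_I(f-f_I^{2^{-k}\de})\to0$ almost everywhere as $k\to\infty$. Summing Lemma \ref{cluster} over the parameters $2^{-k}\de$ gives $\sup_IA_I(f-f_I^\de)\les\de^c$ outside a set of measure $O(\de^c\|f\|_2^2)$. Discard also the set where $\sum1_{I_i^*}>\de^{-3}$.

Suppose that $\mathfrak a_s(x,P)>\e$. Only $O(1)$ rectangles $I\in\D_s$ have $x\in I^*$. For one of them, and some $I_i\supset I$, one of two things happens. Either $|T_s^\pm(\varphi_i1_I,P)(x)|\ge\de^3$, or $|\langle\varphi_i,\phi e^{iQ}\rangle|\ge\de^3|I|$ for an atom on $I$ with $\|P+Q^x\|_s\le1$. In both cases \eqref{vdc} and \eqref{norms} give $\|P+Q_i^x\|_s\le\de^{-C}$.
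\end{proof}

\subsection{Proof of Lemma \ref{cluster}}
Merge the two lists. Then $g_I=f_I^{\de/2}-f_I^\de=\sum_{I_i\supset I}c_i\varphi_i$, where
$$|c_i|\le\de,\qquad\|g_I\|_{u,I}\le2\de,\qquad\sum|I_i|\le5\de^{-2}\|f\|_2^2.$$
Put $M=\de^{-3}$. After discarding $\{\sum1_{I_i^*}>M\}$, we need only consider those $I$ that lie in at most $M$ of the $I_i$. Let $\Lambda$ be a large power of $1/\de$.

We discard a second set. If $I\subset I_i\cap I_j$ and $N=\|Q_i-Q_j\|_I>\Lambda$, then by \eqref{sub} and \eqref{norms},
\begin{equation}\label{sep}
\|Q_i^x-Q_j^x\|_{s(I)}>\Lambda^{1/2}
\end{equation}
on $I^*$, outside a set of measure $O(N^{-c}|I|)$. The rectangles through a given point involve at most $M^2$ pairs $(i,j)$, and for each pair $N$ grows geometrically with the scale. So the total measure removed is $O(M^2\Lambda^{-c}\sum|I_i|)=O(\de\|f\|_2^2)$.

Join two indices $i,j$ with $I_i,I_j\supset I$ if $\|Q_i-Q_j\|_I\le\Lambda$. Call the connected components the \emph{clusters} of $I$. Let $\hat I$ be the ancestor $L=\lceil C\log(1/\de)\rceil$ scales above $I$. Each cluster of $\hat I$ lies in a cluster of $I$. In each cluster of $I$, declare a largest such subcluster \emph{heavy}, if there is one. Call all other indices \emph{light}, and let $n(I)$ be their number.

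If $i$ is light for $I$ and $I_i\supset\hat I$, then the cluster of $i$ at least doubles from $\hat I$ to $I$. So a given index is light for $O(L\log M)$ rectangles through a given point. Hence
\begin{equation}\label{count}
\sum_In(I)|I|\les L^2\de^{-2}\|f\|_2^2.
\end{equation}

For each cluster $k$ of $I$, put $e_k=e^{iQ}1_I$, where $Q$ is a phase from its heavy part, or any of its phases if it has none. By \eqref{vdc}, an atom on $I$ has inner product at most $\de^{30}|I|$ with all but one of the $e_k$. Write, on $I$,
$$g_I=\sum_ka_ke_k+w_I,\qquad a_k=|I|^{-1}\langle g_I,e_k\rangle=O(\de).$$
Then $\|w_I\|_{u,I}\les\de$ and $|\langle w_I,e_k\rangle|\le\de^{20}|I|$. By \eqref{sep} and \eqref{vdc}, for each $P$ all but one of the numbers $T^\pm_{s(I)}(e_k,P)(x)$ are $O(\de^{30})$. So $A_I(\sum a_ke_k)\les\de$ at the points not discarded.

The phases in a heavy subcluster differ by polynomials of oscillation $O(2^{-L}M\Lambda)$ on $I$, and their bumps vary by $O(2^{-L})$ there. Therefore, on $I$,
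$$w_I=\sum_{i\text{ light}}c_i\varphi_i+\sum_kb_ke_k+O(\de^{10}),\qquad|b_k|\les M.$$
If $n(I)=0$, pairing with $e_k$ gives $b_k=O(\de^{10})$, and so $|w_I|\les\de$. If $n(I)\ge1$, pairing with $w_I$ gives $\|w_I\|_2^2\les\de^2n(I)|I|$. By Lemma \ref{single} and \eqref{count},
$$\sum_{n(I)\ge1}\|A_Iw_I\|_q^q\les\de^q\sum_In(I)|I|\les L^2\de^{q-2}\|f\|_2^2.$$
Chebyshev's inequality finishes the proof.\qed

\section{The single-scale estimate: proof of Lemma \ref{single}}\label{ssingle}
By scaling, translation and reflection, we may take $I$ to be the unit square and consider only $\g(t)=(t,t^\alpha)$, $t>0$. We work with $\Q_+$, which equals $\Q$ by \eqref{res}. The other branch uses $\Q_-=\Q$. Linearize the supremum by a bounded measurable map $x\mapsto P_x$ on $X=I^*$. Write $Tf(x)=T_0^+(f,P_x)(x)$ and $\|P\|=\|P\|_0$.

\subsection{Reduction of Lemma \ref{single}}
\begin{lemma}\label{step}
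For every $\e>0$ there is $c>0$ such that the following holds for large $\la$. Suppose that $|f|\le1$, $E\subset X$ and $|E|\ge\la^{-c}$, and that $\|P_x\|\le\la$ and $|Tf(x)|\ge\la^{-c}$ on $E$. Then some $Q\in\Q_+$ satisfies $\|P_x+Q^x\|\le\la^\e$ on a subset of $E$ of measure at least $\la^{-\e}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{single}]
Put $N(E)=\|1_ET\|_{2\to2}$. The $L^2\to L^4$ bound, and interpolation with the $L^{3/2}\to L^3$ bound, give
\begin{equation}\label{impr}
N(E)\les|E|^{1/4},\qquad N(E)\les\|1_ET\|_{\infty\to1}^{1/4}.
\end{equation}
Suppose that $\|P_x+Q^x\|\le M$ on $E$, where $M\ge1$. Use \eqref{conj} and integrate by parts. This leaves the unmodulated integrals over $[1,\sigma]$, $\sigma\le2$, whose multipliers are $O((1+|\xi|)^{-1/2})$. Hence
\begin{equation}\label{sob}
\|1_ETf\|_2\les M\|e^{-iQ}f\|_{H^{-1/2}}.
\end{equation}
By duality, $T^*(1_Eg)=e^{iQ}G$, where $G$ has bounded support and $\|G\|_{H^{1/2}}\les M\|g\|_2$. For two such pairs $(E,Q)$ and $(E',Q')$, mollify the functions $G$ and apply \eqref{vdc}. We get
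\begin{equation}\label{orth}
\|1_ETT^*1_{E'}\|_{2\to2}\les M^2\|Q-Q'\|_I^{-4c_0},
\end{equation}
with $0<c_0<1$ depending only on $m_0$.

Now let $\|P_x\|\le\la$ on $E$, with $\la$ large, and take $\e=c_0/10$. By \eqref{impr} and Lemma \ref{step}, we can remove from $E$ disjoint sets $E_j$, with $\|P_x+Q_j^x\|\le\la^\e$ on $E_j$, until the rest has $N\le\la^{-c/5}$. There are $O(\la^\e)$ of these sets. Group them into connected components, joining $j$ and $k$ when $\|Q_j-Q_k\|_I\le\la^{1/4}$. By \eqref{orth}, the interactions between different components have total norm $O(\la^{4\e-c_0})$. So the union $E'$ of one component satisfies, for some $Q\in\Q_+$,
$$N(E')\ge N(E)-\la^{-c'},\qquad\|P_x+Q^x\|\le\la^{1/2}\ \text{ on }E'.$$

Replacing $P_x$ by $P_x+Q^x\in\V$ does not change $N$. We repeat the argument until the bound on the phases falls below $\de^{-C}$. The losses add up to at most $\de/2$. Thus, if $N(E)\ge\de$, there are $Q\in\Q_+$ and $E'\subset E$ with $N(E')\ge\de/2$ and $\|P_x+Q^x\|\le\de^{-C}$ on $E'$. By \eqref{impr}, $|E'|\gtrsim\de^4$.

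Remove such sets from $X$ for as long as possible, and apply \eqref{sob} to each. For $w$ supported in $I$, we have $|\widehat{e^{-iQ}w}(\xi)|\les(1+|\xi|)\|w\|_{u,I}$. So for all $\de\le1/2$ and $R\ge1$,
$$\|Tw\|_2\les\de\|w\|_2+\de^{-C}\big(R^{-1/2}\|w\|_2+R^2\|w\|_{u,I}\big).$$
Optimize, and combine with the $L^2\to L^4$ bound. This gives $\|Tw\|_3\les\|w\|_2^{1-c}\|w\|_{u,I}^c$. Since $\|w\|_{u,I}\le\|w\|_2$, the lemma holds for every $q\in(2,3]$ with $1-2/q\le c$.
\end{proof}

\subsection{A model with straight lines}
From now on $0<\de\le1/2$. A set is \emph{large} if it has measure at least $\de^C$. We write $U\equiv V$ if $|U-V|\le\de^{-C}$. For polynomials, this refers to all the coefficients.

\begin{lemma}\label{lines}
Let $E$ lie in a fixed bounded subset of $\R^2$, with $|E|\ge\de$. Let $p_{a,b}$ be a measurable family of real polynomials of degree at most $n$. Suppose that $|F|\le1$ and
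$$\Big|\int_0^1F(t,at+b)e^{ip_{a,b}(t)}dt\Big|\ge\de,\qquad(a,b)\in E.$$
Then there is a polynomial $Q$ of degree $O_n(1)$ such that
\begin{equation}\label{concl}
\p_t\big[p_{a,b}(t)+Q(t,at+b)\big]\equiv0\quad\text{for a large set of }(a,b)\in E.
\end{equation}
\end{lemma}
The proof is given in Section \ref{slines}.

\subsection{A technique of localization}
We begin the proof of Lemma \ref{step}. After losing a constant factor in $|E|$, we may assume that $x_1$ lies in an interval $X_1$ of length $1/4$. Parametrize the curves by their first coordinate:
$$y_x(u)=x-\g(x_1-u)=(u,\,x_2-(x_1-u)^\alpha).$$
Here $u$ stays within $1/8$ of $X_1-[1,2]$, so that $t=x_1-u\in[1/2,3]$. The map $(x,u)\mapsto(y_x(u),t)$ preserves measure.

Let $B=J\times J'$ be a dyadic square of side $r$, and let $u_J$ be the left endpoint of $J$. Put
$$X_B=\{x:x_1\in X_1,\ y_x(u_J)\in B\},\qquad\mathfrak c_J(x)=\frac1r\Big|\int_{x_1-J}f(x-\g(t))e^{iP_x(t)}dt\Big|.$$
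Then $|X_B|=r/4$, and $y_x(J)\subset CB$ for $x\in X_B$. Say that a polynomial $Q$ \emph{fits $x$ on $J$ within $M$} if $P_x+Q^x$ has oscillation at most $M$ on $x_1-J$. For $Q$ of bounded degree, these functions lie in a fixed span of powers of $t$, so \eqref{jet} applies to them.

\begin{lemma}\label{scales}
Let $0<\eta<1$, $D=\lceil1/\eta\rceil$, and let $r_*$ be the largest power of $2$ not exceeding $\la^{-\eta}$. There are $c,C$, depending on $\eta$, such that the following holds for $r=r_*$ and $\de\ge\la^{-c}$. If $S\subset E\cap X_B$, $|S|\ge\de r$ and $\mathfrak c_J\ge\de$ on $S$, then some $Q$ of degree at most $D$ fits $x$ on $J$ within $\de^{-C}$, for all $x$ in a subset of $S$ of measure at least $\de^Cr$.
\end{lemma}
\begin{proof}
For $r\le1/\la$ the assertion holds with $Q=0$. Let $K\sim\la^\kappa$ be a power of $2$, where $\kappa>0$ will depend only on $\eta$. We pass from the scale $\rho$ to $r=K\rho\le r_*$, and a bounded number of such steps suffices. At each step we may decrease $c$. So we may assume that any fixed positive power of $\la$ dominates all the powers of $1/\de$ that occur.

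{\bf Step 1: a rough fit.} Divide $J$ into $K$ intervals $j$ of length $\rho$. For each $x\in S$, at least $\de K/2$ of them have $\mathfrak c_j(x)\ge\de/2$. These pairs $(x,j)$ belong to $O(K^2)$ squares $b$ of side $\rho$. By the induction hypothesis, there are $\de^CK^2$ squares $b$, with sets $S_b\subset S\cap X_b$ of measure at least $\de^C\rho$, on which a polynomial $Q_b$ fits on the base of $b$ within $\de^{-C}$. By \eqref{jet}, it fits on $J$ within $\de^{-C}K^{C_0}$. Here and below, $C_0$ depends only on $D$.

Each $x$ lies in at most $K$ of the sets $S_b$, one for each $j$. By Cauchy--Schwarz, $\sum_{b,b'}|S_b\cap S_{b'}|\ge\de^CK^2r$. Pairs whose bases are within $\de^{C'}r$ of each other contribute $O(\de^{C'}K^2r)$, and can be ignored. For the other pairs,
$$|X_b\cap X_{b'}|\le\de^{-C}r/K^2,$$
because the $x_1$-derivative of $(x_1-u)^\alpha-(x_1-u')^\alpha$ has size $|u-u'|$. So some square $b_0$ has $\de^CK^2$ partners $b$ with $|S_b\cap S_{b_0}|\ge\de^Cr/K^2$.

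For a partner $b$, we have $|\g'(t)\cdot\nabla(Q_b-Q_{b_0})(y)|\le\de^{-C}K^{C_0}/r$ on a subset of $CB\times[1/2,3]$ of relative measure $\de^CK^{-2}$. By \eqref{sub}, the oscillation of $Q_b-Q_{b_0}$ on $CB$ is at most $\de^{-C}K^{C_0}$, with a larger $C_0$. Hence $Q_0=Q_{b_0}$ fits on $J$ within $M=\de^{-C}K^{C_0}$ throughout the union $S_1$ of the partner sets. Also $|S_1|\ge\de^Cr$. Fix $\kappa=\eta/(16C_0)$, so that $Mr^{1/8}\le\de^{-C}\la^{-\eta/16}$ is negligible.

{\bf Step 2: straightening.} Rescale $B$ to the unit square, and let $F$ be the rescaled function $fe^{-iQ_0}1_{CB}$. With $t_0=x_1-u_J$, the arcs become
$$(\tau,b+\zeta(\tau)),\qquad\zeta(\tau)=\int_0^\tau\alpha(t_0-rv)^{\alpha-1}dv=a\tau+O(r),\qquad0\le\tau\le1.$$
Here $a=\alpha t_0^{\alpha-1}$ and $dx\sim r\,da\,db$. Let $\tilde F$ be $F$ mollified in the second variable at scale $r^{1/2}$. Uniformly in $\sigma\le1$,
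$$\Big\|\int_0^\sigma(F-\tilde F)(\tau,b+\zeta(\tau))\,d\tau\Big\|_{L^2(dt_0db)}\les r^{1/8}.$$
Indeed, apply Plancherel in $b$ and then Schur's test, using the first derivative bound $|\int e^{i\xi(\zeta(\tau)-\zeta(\tau'))}dt_0|\les(1+|\xi||\tau-\tau'|)^{-1}$.

On $S_1$, the rescaled phase $P_x+Q_0^x$ has derivative $O(M)$. Integrating by parts, we may replace $F$ by $\tilde F$ in $\mathfrak c_J$, with an error of $L^2$ norm $O(Mr^{1/8})$. Replacing the arc by its tangent line then costs $O(r^{1/2})$. Replacing the phase by a polynomial of bounded degree costs $O(Mr)$.

Lemma \ref{lines} now gives a polynomial $Q_1$. By \eqref{concl} and \eqref{sub}, $|\nabla Q_1|\le\de^{-C}M$ on bounded sets. So returning from lines to arcs changes $Q_1$ by $O(1)$. In the original coordinates, $Q=Q_0+Q_1$ fits on $J$ within $\de^{-C}$, on a subset of $S_1$ of measure $\de^Cr$.

{\bf Step 3: the degree.} By Fubini's theorem and \eqref{jet}, there are $y_0\in CB$ and a large set of $t$ such that, with $x=y_0+\g(t)$,
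$$|(Q^x)^{(j)}(t)|\le\de^{-C}(\la+r^{-j}),\qquad1\le j\le\deg Q.$$
This derivative equals $(-\g'(t)\cdot\nabla)^jQ(y_0)$, plus a bounded combination of the derivatives of $Q$ at $y_0$ of orders $1,\dots,j-1$. Induction and \eqref{sub} give $|\p^\nu Q(y_0)|\le\de^{-C}(\la+r^{-|\nu|})$ for $\nu\ne0$. Since $\la r^D\le1$, the Taylor terms of degree greater than $D$ are at most $\de^{-C}$ on $CB$. We delete them.
\end{proof}

\begin{proof}[Proof of Lemma \ref{step}]
Let $\de=\la^{-c}$, and let $r=r_*$ with $c$ small compared with $\eta$. For $x\in E$, the average of $\mathfrak c_J(x)$ over $J$ is $\gtrsim\de$. So some square $B$ satisfies the hypothesis of Lemma \ref{scales}, with a power of $\de$ in place of $\de$. We obtain a polynomial $Q$ that fits on a set $S\subset E$ with $|S|\ge\de^Cr$.

The operator $\mathcal L$ annihilates $P_x$. Hence $|\sum t^\mu D_\mu Q(y)|\le\de^{-C}r^{-d-1}$ on a subset of $CB\times[1/2,3]$ of large relative measure. By \eqref{sub},
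$$|\p^\nu D_\mu Q|\le\de^{-C}r^{-d-1-|\nu|}\quad\text{on }CB.$$
By Lemma \ref{null}, there is an integer $m>d$, \emph{independent of $\eta$}, such that the following are at most $M=\de^{-C}r^{-m}$ on $CB$: the derivatives of $Q$ of orders $m_0,\dots,m_0+d+1$, and the derivatives of $D_\mu Q$ of orders less than $m_0$.

Let $\tilde Q$ be the Taylor polynomial of $Q$ of degree $m_0-1$ at the center of $B$. Each $D_\mu\tilde Q$ has coefficients $O(M)$. So $\tilde Q$ is within $O(M)$ of some $Q_*\in\Q_+$, and the derivatives of $Q-Q_*$ of order at most $d$ are $O(M)$ on $CB$. For $x\in S$, the first $d$ derivatives of $P_x+Q_*^x\in\V$ are therefore $O(M)$ at a point. By \eqref{jet}, $\|P_x+Q_*^x\|\les M$. We may assume $\e<1$. Take $\eta=\e/(2m)$, and then take $c$ small.
\end{proof}

\section{Proof of Lemma \ref{lines}}\label{slines}
In this section, variables range over boxes of size at most $\de^{-C}$, and polynomials have bounded degree. Polynomials chosen in dependence on a parameter may be given rational coefficients, so the choices are measurable. We use two facts repeatedly.
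\begin{itemize}
\item If the values of a polynomial are $\equiv0$ on a large set, then its coefficients are $\equiv0$. This is \eqref{sub}.
\item If a set $S$ of pairs $(x,y)$ is large, then so is $\{(x,y_1,\dots,y_k):(x,y_i)\in S\text{ for all }i\}$, by H\"older's inequality. We call this \emph{duplicating} $y$. To \emph{fix} a variable is to choose a value with a large fiber.
\end{itemize}

\subsection{Reduction to a functional equation}
\begin{lemma}\label{ring}
Let $\varphi,\theta,\Theta_r$ be real measurable functions, and let $\rho_r$ be polynomials. Suppose that
\begin{equation}\label{fe}
\Theta_r(v+ru)\equiv\varphi(v)+r\theta(u)+\rho_r(u,v)
\end{equation}
on a large set $S$ of triples $(r,u,v)$. Then there are polynomials $\varphi_0,\theta_0$ such that $\varphi(v)\equiv\varphi_0(v)$ and $\theta(u)\equiv\theta_0(u)$ on a large subset of $S$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lines}]
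For $|g|\le1_E$ and an interval $J\subset[0,1]$, define the \emph{dual function}
$$\Phi=\int\Phi_a\,da,\qquad\Phi_a(t,z)=1_J(t)g(a,z-at)e^{ip_{a,z-at}(t)}.$$
By hypothesis, some dual function has $\|\Phi\|_2\ge\de^C$. We use the Gowers norms, defined by $\|\Phi\|_{U^1}=|\int\Phi|$ and $\|\Phi\|_{U^{s+1}}^{2^{s+1}}=\int\|\Phi(\cdot+h)\overline\Phi\|_{U^s}^{2^s}dh$. A superscript $[\omega]$ denotes complex conjugation when $|\omega|$ is odd.

{\bf Step 1: control by a Gowers norm.} Expanding one factor in $\|\Phi\|_2^2$ shows that $\Phi$ correlates with $e^{ip_{a,b}}$ on a large set of lines. Applying Cauchy--Schwarz $n+1$ times on each line, we get
$$\int\prod_{\omega\in\{0,1\}^{n+1}}\Phi^{[\omega]}\big(y+(\omega\cdot\tau)(1,a)\big)\,dy\,d\tau\,da\ge\de^C.$$
Discard those $\tau$ for which two of the numbers $\omega\cdot\tau$ are within $\de^{C'}$ of each other. Substitute $h=\tau_1(1,a)$ and $\tau=\tau_1\mu$, and fix $\mu$. We find that $|\int\chi(h)\prod_\omega\Phi^{[\omega]}(y+(\omega\cdot\mu)h)\,dy\,dh|\ge\de^C$ for some $|\chi|\le1$.

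Now use the usual generalized von Neumann argument. Shift $(y,h)$ by $(k_0,0)+\sum_{\omega\ne0}(k_\omega,-k_\omega/(\omega\cdot\mu))$. Each factor other than $\Phi(y)$ is independent of one of the new variables, and is removed by one application of Cauchy--Schwarz. So $\|\Phi\|_{U^s}\ge\de^C$ for $s=2^{n+1}$.

It remains to prove, by induction on $s$, that $\|\Phi\|_{U^s}\ge\de$ implies \eqref{concl}. For $s=1$ this follows from \eqref{vdc}, with $Q=0$. Assume it for $s$, and let $\|\Phi\|_{U^{s+1}}\ge\de$.

{\bf Step 2: differences.} We have
$$\|\Phi\|_{U^{s+1}}^{2^{s+1}}=\int\Big|\int\prod_{\omega\in\{0,1\}^s}\Phi^{[\omega]}(y+\omega\cdot k)\,dy\Big|^2dk.$$
Expand each factor with its own slope $a_\omega$, and apply Cauchy--Schwarz in the slopes. This bounds the right side by $C\int\|\Psi_h\|_{U^s}^{2^s}dh$, where $\Psi_h=\int\Phi_a(\cdot+h)\overline{\Phi_a}\,da$. Each $\Psi_h$ is again a dual function.

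By induction, for each $h=(h_1,h_2)$ in a large set $\mathcal H$, there are a polynomial $Q_h$ and a large set of $(a,b)$ such that
\begin{equation}\label{diff}
p'_{a,b'}(t+h_1)-p'_{a,b}(t)\equiv(1,a)\cdot\nabla Q_h(t,at+b),
\end{equation}
where $b'=b+h_2-ah_1$ and $(a,b')\in E$.

Put $\psi_a(t,z)=p'_{a,z-at}(t)$. Then $\psi_a(y+h)-\psi_a(y)\equiv(1,a)\cdot\nabla Q_h(y)$ on a large set of $(a,y,h)$. Duplicate $a$, and fix two slopes at distance at least $\de^C$. Solving the resulting linear system gives a function $\xi:\R^2\to\R^2$ with
$$\xi(y+h)-\xi(y)\equiv\nabla Q_h(y)$$
on a large set. Duplicate $h$, substitute $y=\sigma-h-h'$, and fix $\sigma$. We obtain $A(h,h')\equiv A(h',h)$ on a large subset of $\mathcal H^2$, where
$$A(h,h')=\nabla Q_h(\sigma-h-h')+\xi(\sigma-h).$$

The function $A$ is polynomial in its second argument. Duplicate $h'$ as often as is needed for interpolation, and fix nodes whose interpolation determinant is at least $\de^C$. At these nodes, the values $A(h,h')$ agree with polynomials in $h$. Interpolation shows that, for all $h$ in a large subset of $\mathcal H$,
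$$\nabla Q_h(\cdot)\equiv R(\cdot,h)+c(h).$$
Here $R$ is a polynomial in all its variables, and $c(h)=-\xi(\sigma-h)$.

{\bf Step 3: polynomial dependence on the intercept.} Insert this into \eqref{diff}, and for each of a large set of slopes fix $b=b(a)$. On a large set of $(a,h)$ we obtain
\begin{equation}\label{lin}
p'_{a,b(a)+h_2-ah_1}(t)\equiv(1,a)\cdot c(h)+\pi_a(t,h),
\end{equation}
with polynomials $\pi_a$. At $t=0$, the left side is a function $\theta_a(h_2-ah_1)$.

Duplicate $a$ to $(a_1,a_2,a)$, keeping the three slopes $\de^C$-separated, and fix $a_1,a_2$. Write
$$a=\frac{a_1+ra_2}{1+r},\qquad v=h_2-a_1h_1,\qquad u=h_2-a_2h_1.$$
Eliminating $c(h)$ from the three equations gives \eqref{fe}, with $\varphi=\theta_{a_1}$ and $\theta=\theta_{a_2}$. By Lemma \ref{ring}, $c(h)$ agrees with a polynomial on a large set of pairs $(a,h)$ satisfying \eqref{lin}. Fix $h_1$. We conclude that, on a large subset of $E$,
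\begin{equation}\label{polyb}
p'_{a,b}(t)\equiv\p_tR_a(b,t)\quad\text{with polynomials }R_a.
\end{equation}

{\bf Step 4: conclusion.} Remove such subsets from $E$ until the remaining dual function has $U^{s+1}$ norm less than $\de/2$. By the triangle inequality, one removed subset gives a dual function of $U^{s+1}$ norm at least $\de^C$, and hence of $L^2$ norm at least $\de^C$. Approximate the error polynomials in \eqref{polyb} by elements of a $\de^{C'}$-net, and pass to one cell of the net. Absorbing constants into $g$, we may assume that $p_{a,b}(t)=R_a(b,t)$ and $\|\Phi\|_2\ge\de^C$.

For some $a$, the function $G(b)=\int\Phi(t,at+b)e^{-iR_a(b,t)}dt$ then has $\|G\|_2\ge\de^C$. Expand $\Phi$ with slope $a'$, discard $|a-a'|<\de^{C'}$, and substitute $b'=b+(a-a')t$ for $t$. This writes $G$, up to a negligible error, as an integral in $(a',b')$ of total weight at most $\de^{-C}$. The integrands are polynomial phases in $b$ restricted to intervals. So $G$ correlates with one of them.

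This means that $|\int_\Pi\Phi e^{iQ}|\ge\de^C$ for a polynomial $Q$ and a parallelogram $\Pi$. Expand $\Phi$ once more and apply \eqref{vdc} on each line. This gives \eqref{concl}.
\end{proof}

\subsection{Proof of Lemma \ref{ring}}
We use two results from \cite[Sections 3 and 5]{Ta}. They are stated there for open sets, and extend to bounded measurable sets by regularity.
\begin{itemize}
\item (Balog--Szemer\'edi--Gowers) Suppose that $A,B\subset\R^2$ have measure at most $K$, where $K\ge2$, and that $\|1_A*1_B\|_2\ge1/K$. Then there is a bounded open set $G=-G$, with $|G|\le K^C$, such that $G+G$ lies in $K^C$ translates of $G$ and some translate of $G$ meets $A$ in measure at least $K^{-C}$.
\item (Ruzsa) If $|Y|>0$ and $|Z+Y|\le K|Y|$, then $Z$ lies in $K$ translates of $Y-Y$.
\end{itemize}

{\bf Step 1: additive structure.} Passing to a large subset of $S$, we may assume three things. All the functions are bounded. The values of $r$ satisfy $|r|\ge\de^C$ and have mutual ratios in $[1/2,2]$. Every pair $(u,v)$ that occurs has a large fiber. Fix one value of $r$, with large slice $S_0$, and rescale $u$, $\theta$ and $r$ so that this value is $1$.

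By Cauchy--Schwarz, $S_0$ contains a large set of cubes $\{x+\sum_{i=1}^3\omega_i\tau_ie_i\}_{\omega\in\{0,1\}^3}$, where $e_1=(1,0)$, $e_2=(0,1)$ and $e_3=(1,-1)$. The alternating sum over a cube eliminates $\varphi$, $\theta$ and $\Theta_1$. So $\p_u\p_v(\p_u-\p_v)\rho_1\equiv0$, and $\rho_1$ is $\equiv$ a sum of polynomials in $u$, in $v$ and in $u+v$. Absorbing these, we may assume that
$$\Theta_1(u+v)\equiv\varphi(v)+\theta(u)\quad\text{on }S_0.$$

Let $A$ and $B$ be the graphs of $\theta$ over $U$ and of $\varphi$ over $V$, thickened vertically by $1$. At first, $U$ consists of the $u$ with a large fiber in $S_0$, and $V$ of all $v$ that occur. The integral of $1_A*1_B$ over a $\de^{-C}$-thickening of the graph of $\Theta_1$ is at least $\de^C$. So the first result applies and gives a set $G$.

Say that a set is \emph{covered} if it lies in $\de^{-C}$ translates of $G$. Sums and differences of covered sets are covered. Let $A'$ be a large part of $A$ in one translate of $G$. Ruzsa's lemma with $Y=A'$ shows that vertical segments of length $\de^{-C}$ are covered. Shrink $U$ to the projection of $A'$. Then $A$ is covered.

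Next keep only those $v$ with a large fiber in $S_0\cap(U\times\R)$. Fix the value of $u+v$, and shrink $V$ to the $v$ in the resulting slice. Then $B$ is covered as well. We restrict $S$ to $(u,v)\in U\times V$, and it remains large.

{\bf Step 2: the polynomial term.} Let $Z=\{z:(0,z)\in A+A-A-A\}$. Since $A+\{0\}\times Z$ is covered, $Z$ lies in $\de^{-C}$ unit intervals. The same holds with $B$ in place of $A$.

Take any $r$ with a large slice, and use the coordinates $u$ and $\sigma=v+ru$. The slice contains a large set of quadruples $(u,\sigma)$, $(u+\tau,\sigma)$, $(u',\sigma')$, $(u'+\tau,\sigma')$. The alternating sum of \eqref{fe} over such a quadruple eliminates $\Theta_r$. So the alternating sum of $\rho_r$ lies in a union of $\de^{-C}$ unit intervals. Being a polynomial that vanishes at $\tau=0$, it is $\equiv0$. Hence $\rho_r\equiv\mu_ru+\pi_r(\sigma)$ for a number $\mu_r$ and a polynomial $\pi_r$. After changing $\Theta_r$,
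\begin{equation}\label{der}
\Theta_r(v+ru)\equiv\varphi(v)+r\theta(u)+\mu_ru.
\end{equation}
This holds on large slices for a large set $\mathcal R$ of $r$. We may assume that $\mu_r$ is bounded on $\mathcal R$, without any quantitative bound.

{\bf Step 3: $\mu_r\equiv0$.} Identify $\R^2$ with the ring $\R[\varepsilon]/(\varepsilon^2)$, and put $\tilde r=r+\varepsilon\mu_r$. Call an element $z$ \emph{good} if $zG$ is covered. The element $1$ is good, and a bounded number of ring operations preserves goodness.

Each $\tilde r$ with $r\in\mathcal R$ is good. Indeed, fix $v+ru$ in \eqref{der}. Then a large part of $\tilde rA$ lies in a translate of $-B$, thickened vertically by $\de^{-C}$. So there is a large set $Y$ lying in one translate of $G$ and in one translate of $\tilde rG$. Since $|\tilde rG+Y|\le r^2|G+G|$, Ruzsa's lemma applies.

If $z$ is real and $\varepsilon z$ is good, then
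\begin{equation}\label{vert}
z\equiv0,\qquad\text{because}\quad|z||U|^2\le|A+\varepsilon zA|\le\de^{-C}.
\end{equation}

For every $x\in[0,2]$, the function $r-xr'$ on $\mathcal R^2$ has a level set of length at least $\de^C$. So $x=(r_1-r_2)/(r_3-r_4)$ with $r_i\in\mathcal R$ and $|r_3-r_4|\ge\de^C$. Choose such a representation, and define the bounded function $\kappa$ by
$$\frac{\tilde r_1-\tilde r_2}{\tilde r_3-\tilde r_4}=x+\varepsilon\kappa(x).$$
Clearing denominators and using \eqref{vert}, we find
$$\kappa(x+x')\equiv\kappa(x)+\kappa(x'),\qquad\kappa(1)\equiv0,\qquad\kappa(r)\equiv\mu_r\quad(r\in\mathcal R),$$
uniformly for arguments in $[0,2]$. In particular, $2\kappa(x)\equiv\kappa(2x\bmod1)$ on $[0,1]$. Thus
$$2\sup_{[0,1]}|\kappa|\le\sup_{[0,1]}|\kappa|+\de^{-C}.$$
It follows that $\kappa\equiv0$ on $[0,2]$, and so $\mu_r\equiv0$.

{\bf Step 4: conclusion.} We may now delete the last term of \eqref{der}. Prune again, so that each pair $(u,v)$ has a large fiber. Duplicate $u$ with $r$ and $v+ru$ held fixed, and eliminate $r=-(v-v')/(u-u')$. On a large set of $(u,v,u',v')$, with both differences at least $\de^C$ in size,
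$$\frac{\varphi(v)-\varphi(v')}{v-v'}\equiv\frac{\theta(u)-\theta(u')}{u-u'}.$$
Fix $u'$ and $v'$. Duplicate $v$, and fix the new copy. Both quotients are then $\equiv$ one constant on a large set of pairs $(u,v)$. These pairs carry a large subset of $S$.\qed

\section{Sharpness of Theorem \ref{main}}\label{sharp}
By symmetry, suppose that $Q\in\Q_+\setminus\Q$. Let $P_x\in\V$ be the element with $P_x+Q^x=0$ on $t>0$. Then $w_x(t)=(P_x+Q^x)(-t)$, $t>0$, is a combination of a fixed finite set of positive powers of $t$. Its coefficients are continuous in $x$, and they do not all vanish at some point $x_0$. So they have norm $\sim1$ on a ball $B$ around $x_0$.

Let $f=\chi e^{i\la Q}$, where $\chi\in C_c^\infty$ equals $1$ on $B-\g([-1,1])$. For $x\in B$, the principal value integral with the phase $\la P_x$ equals
$$e^{i\la Q(x)}\int_0^1\big(1-e^{i\la w_x(t)}\big)\frac{dt}t+O(1).$$
The integrand has nonnegative real part. If $\la^{-c}\le2^s\le1/2$, then $\la w_x$ has oscillation at least $\la^{1/2}$ on $[2^s,2^{s+1}]$. By \eqref{vdc}, each such interval contributes $\gtrsim1$ for large $\la$. The integral is therefore $\gtrsim\log\la$ on $B$, while $\|f\|_p$ does not depend on $\la$. This completes the proof of Theorem \ref{main}.\qed

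\end{document}
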